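# Global regularity for the inhomogeneous Muskat problem up to slope √3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the stable two-dimensional Muskat problem in a medium whose permeability jumps across a horizontal line. Every bounded Lipschitz interface of slope at most $\sqrt3$, at positive distance above that line, generates a global solution that is smooth for positive time. No further condition is imposed on the permeability contrast, the amplitude or the distance. The constant $\sqrt3$ is optimal for the underlying maximum principle. For small contrast, including the classical homogeneous equation, all slopes below $L_*\approx2.9845$ are allowed, and this constant is optimal in the same sense.

## 1. Introduction

Two fluids have equal viscosity and densities $\rho^+<\rho^-$, with the lighter one on top. The permeability is $\kappa^+$ above a horizontal line and $\kappa^-$ below it. Let $f(x,t)>0$ be the height of the interface **above that line**, and set
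$$K=\frac{\kappa^+-\kappa^-}{\kappa^++\kappa^-}.$$
After multiplying time by $\kappa^+(\rho^--\rho^+)/2\pi$, the contour equation of [1, 2] becomes (see §2.1)
$$f_t=N[f]:=N_0[f]+KN_1[f],\tag{1}$$
where
$$N_0[f]=\mathrm{PV}\!\int_{\mathbb R}\frac{(x-y)(f'(x)-f'(y))}{(x-y)^2+(f(x)-f(y))^2}dy,\qquad N_1[f]=\mathrm{PV}\!\int_{\mathbb R}\frac{(x-y)(f'(x)+f'(y))}{(x-y)^2+(f(x)+f(y))^2}dy .$$
The case $K=0$ is the homogeneous equation, and $K=1$ describes an impermeable bottom.

### Previous results

* **Permeability jump.** Alonso-Orán and Granero-Belinchón [1] construct global, exponentially decaying weak solutions in $L^\infty_tW^{1,\infty}\cap L^2_tH^{3/2}$ for periodic data of sufficiently small slope. They need further inequalities linking contrast, amplitude and depth. Patel and Shankar [14] obtain unique analytic solutions, also with a viscosity jump. Their Wiener-norm hypotheses imply slope less than 1 and amplitude less than the depth. Small $H^2$ data for the one-phase problem are treated in [12].
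* **$K=0$.** The slope maximum principle and global weak solutions are known for slope less than 1 [10, 6]. Cameron [3] proves global regularity when $(\sup f_0')(\sup(-f_0'))<1$, with uniqueness for $C^{1,\varepsilon}$ data. He proves a comparison principle for slope less than $1/\sqrt3$ in [4]. Other large-slope results assume smallness in another critical norm [11] or are local in time [15]. Some restriction is necessary, since interfaces can overturn [5, 2].
* **$K=1$.** Zlatoš [16] proves the slope maximum principle for slope at most $3/10$. He deduces finite-time singularity formation for nonzero periodic $H^3$ data of such slope that touch the bottom.

### New results

Define
$$\ell(z)=\frac{3(1+z^2)+\sqrt{17z^4+10z^2+9}}{4z},\qquad L_*=\min_{z>0}\ell(z)\approx2.9845 .$$
The square root is at least $(11z^2+7)/3$, so $2.98<4\sqrt5/3\le L_*\le\ell(1)=3$. The size of the largest corner of a Lipschitz function is
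$$\mathfrak c(f_0)=\lim_{r\to0}\ \operatorname*{ess\,sup}_{|x-y|\le r}|f_0'(x)-f_0'(y)| .$$
It vanishes when $f_0'$ is uniformly continuous.

A *global solution* is a function $f\in C([0,\infty);L^\infty(\mathbb R))$ which, on each strip $\mathbb R\times[\tau,T]$ with $\tau>0$, is smooth with bounded derivatives, has positive infimum, and satisfies (1).

**Theorem 1.** For each $L<L_*$ there is $K_0(L)>0$ with the following property. Let $K\in(-1,1]$, $f_0\in W^{1,\infty}(\mathbb R)$, $h=\inf f_0>0$ and $L=\|f_0'\|_\infty$. Assume
$$L\le\sqrt3,\qquad\text{or}\qquad L<L_*\ \text{ and }\ |K|\le K_0(L).\tag{H}$$

**(i)** There is a global solution with $f(0)=f_0$ such that
$$h\le f\le\sup f_0,\qquad |f_x|\le L,\qquad \|\partial_x^kf(t)\|_\infty\le \frac{C(k,L)}{\min(t,h)^{k-1}}\quad(k\ge2).\tag{2}$$

**(ii)** If $\mathfrak c(f_0)<1/10$ or $L<1/\sqrt3$, it is the only global solution with this datum and with $|f_x|\le L$.

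**(iii)** If $f_0$ is $2\pi$-periodic with mean $\bar f$, the solution can be taken periodic, and for every $k$
$$\|f(t)-\bar f\|_{C^k}\le C(k,K,f_0)\,e^{-\lambda_1t}\quad(t\ge1),\qquad \lambda_1=\pi(1-Ke^{-2\bar f}).$$
This is the decay rate of the linearized equation. If $|K|<1$ and $L\le\sqrt3$, then with $\mu=(1-|K|)/11$,
$$\operatorname{osc}f(t)\le e^{-\mu t}\operatorname{osc}f_0,\qquad\|f_x(t)\|_\infty\le e^{-\mu t}L .$$
Under the hypothesis of (ii), $f\in L^2(0,T;H^{3/2}(\mathbb T))$ for all $T$.

**(iv)** If $|K|<1$, a global solution also exists for $2\pi$-periodic data satisfying (H) with $\min f_0=0<\bar f$. It detaches from the line at once: $f(x,t)\ge(1-e^{-\mu t})\bar f$.

**Theorem 2.** In each case below there is a smooth positive $2\pi$-periodic datum with $\|f_0'\|_\infty=L$ whose local smooth solution has $\|f_x(t)\|_\infty>L$ for small $t>0$:

(a) $L>\sqrt3$ and $K$ is sufficiently close to 1;

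(b) $L>L_*$ and $K\in(-1,1]$ is arbitrary.

The hypotheses of [1] force $\pi L\cosh(\pi L)<2$, hence $L<1/2$. Thus (i)–(iii) apply to all data considered there, and add smoothness and uniqueness. For $K=0$, the two-sided slope bound for global regularity rises from 1 to $L_*$. For $K=1$, the maximum-principle constant rises from $3/10$ to its optimal value $\sqrt3$. Together with [16], Theorem 1 shows that a smooth nonconstant periodic interface of slope at most $3/10$ on the half-plane becomes singular exactly when it initially touches the bottom.

Theorem 2 concerns the maximum principle; we do not claim blow-up above these thresholds. We do not prove uniqueness for steep data with large corners. We also do not treat viscosity jumps, or the arbitrarily large one-sided slopes allowed in [3].

**Method.** For slope greater than 1, the kernel in the equation for $f_x$ can be negative. However, a chord slope reaches the unfavourable range only after crossing a favourable one. Identity (7) below exploits this by subtracting an exact derivative. For regularity we use two-point maximum principles, following [13, 3], with a small Hölder exponent as in [8]. Higher derivatives are controlled by nonlinear lower bounds of the kind used in [9, 7].

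## 2. Preliminaries

Until §6, $f$ is smooth and periodic, and $|K|\le1$. Constants do not depend on the period unless it is specified. We use the standard fact that the maximum of a smooth family of functions is locally Lipschitz in time, with derivative almost everywhere equal to the time derivative at a maximizer.

### 2.1. Reduction to (1)

Put
$$\mathcal P_a(s)=\frac{\sinh a}{\cosh a-\cos s},\qquad \mathcal Q_a(s)=\frac{\sin s}{\cosh a-\cos s}=2\,\mathrm{PV}\sum_{n\in\mathbb Z}\frac{s+2\pi n}{(s+2\pi n)^2+a^2}.$$
Our $f$ is the function $f+h_2$ of [1]. In our units the equation there is
$$f_t=N_0[f]+\frac K{4\pi}\iint_{\mathbb T^2}\big[f'(x)\mathcal P_{f(x)}+\mathcal Q_{f(x)}\big](x-z)\,\mathcal P_{f(y)}(z-y)f'(y)\,dz\,dy .$$
For $a,b>0$, Fourier series give $\mathcal P_a*\mathcal P_b=2\pi\mathcal P_{a+b}$ and $\mathcal Q_a*\mathcal P_b=2\pi\mathcal Q_{a+b}$. With $\Sigma=f(x)+f(y)$, the second term is therefore
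$$\frac K2\int_{\mathbb T}\big[f'(x)\mathcal P_\Sigma+\mathcal Q_\Sigma\big](x-y)f'(y)\,dy .$$
Since $f'(y)\mathcal P_\Sigma-\mathcal Q_\Sigma=\partial_y\log(\cosh\Sigma-\cos(x-y))$, this equals $KN_1[f]$. This is the classical method of images.

### 2.2. Formulas

Write
$$p=f'(x),\quad q=f'(x+s),\quad u=\frac{f(x+s)-f(x)}s,\quad v=-\frac{f(x+s)+f(x)}s .$$
Then $u_x=(q-p)/s$ and $u_s=(q-u)/s$. For fixed $p$ define
$$B(z)=\frac{z-p}{1+z^2},\quad A(z)=\frac{(z-p)^2}{1+z^2},\quad G(z)=-A'(z)=\frac{2(p-z)(1+pz)}{(1+z^2)^2}=\operatorname{Im}\frac{(1+ip)^2}{(1+iz)^2}.$$
Note that
$$B'(z)=\frac{1+2pz-z^2}{(1+z^2)^2}=\operatorname{Re}\frac{1+ip}{(1+iz)^2}.$$

We have $N=\mathrm{PV}\int\partial_x(\arctan u+K\arctan v)\,ds$, so the mean is conserved. Over $\mathbb R\setminus\{0\}$, the integrals of $\partial_s\arctan u$ and $\partial_s\arctan v$ are $0$ and $\pi$. Subtracting them gives
$$N_0=\mathrm{PV}\!\int B(u)\frac{ds}s,\qquad N_1=\pi+\mathrm{PV}\!\int B(v)\frac{ds}s=\pi+\operatorname{Im}\,[Z'\Phi(Z)].\tag{3}$$
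Here $Z=x+if(x)$ and $\Phi(\zeta)=\mathrm{PV}\int(\zeta-y+if(y))^{-1}dy$. If $f\ge h>0$, then
$$|\Phi^{(n)}(\zeta)|\le C_nh^{-n}\qquad(n\ge1,\ \operatorname{Im}\zeta\ge0).\tag{4}$$
Differentiating (3), and using $(q-p)B'(u)s^{-2}=-G(u)s^{-2}+\partial_s(B(u)/s)$, we get
$$\partial_xN_0=-\mathrm{PV}\!\int\Big[\frac{G(u)}{s^2}+\frac{f''(x)}{s(1+u^2)}\Big]ds,\tag{5}$$
$$\partial_xN_1=f''\operatorname{Re}\Phi(Z)+\operatorname{Im}\,[Z'^2\Phi'(Z)]=f''\operatorname{Re}\Phi(Z)-\int\frac{G(v)}{s^2}ds .\tag{6}$$

**Lemma 3.** For $\gamma\ge0$, $N$ is a smooth map from $\{f\in C_b^{\gamma+3/2}:\inf f>0\}$ to $C_b^\gamma$. It and its derivatives are bounded on bounded sets on which $\inf f$ is bounded away from zero.

*Proof.* Use (3) in the Banach algebra $C_b^\gamma$. For $|s|\le1$, the linear maps $f\mapsto u$ and $f\mapsto u-p$ have norms $O(1)$ and $O(|s|^{1/2})$. Also $B(v)/s=-(\Sigma+ps)/(s^2+\Sigma^2)$, with $\Sigma=f(x)+f(x+s)$, is nonsingular. For $|s|\ge1$ we may replace $B(z)$ by $B(z)+p=z(1+pz)/(1+z^2)$, and the maps $f\mapsto u,v$ have norm $O(1/|s|)$. Thus the integrands and their derivatives in $f$ have integrable bounds. ∎

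These bounds also allow passage to the limit in $N$ along sequences that are bounded in $C_b^2$, bounded away from zero, and convergent in $C^1_{\rm loc}$.

### 2.3. The height

**Lemma 4.** Let $f>0$ solve (1) with $|f_x|\le3$. Then $\max f$ is nonincreasing and $\min f$ is nondecreasing. If the period is $2\pi$, both $\max f-\bar f$ and $\bar f-\min f$ satisfy $y'\le-cy$. Here $c=\mu$ if $|K|<1$, and $c=c(\min f(0))>0$ if $K=1$.

*Proof.* Suppose $p=0$. Put $a=f(x)$ and $\xi=2a(a+f(x+s))/s^2$. Substituting $\pi=\int2a(s^2+4a^2)^{-1}ds$ in (3) gives
$$N=\int\frac{f(x+s)-a}{s^2(1+u^2)}(1-K\rho)\,ds,\qquad\rho=\frac{(1+u^2)(1-\xi)}{(1+\xi)^2+u^2}.$$
Clearly $\rho\le1/(1+\xi)$. The inequality $\rho\ge-1$ reads $\xi^2+(1-u^2)\xi+2+2u^2\ge0$. This is affine in $u^2$, and holds at $u^2=0$ and $u^2=9$. Hence $1-K\rho\ge1-|K|$, which proves monotonicity.

At a minimum of a $2\pi$-periodic $f$,
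$$\int_{\mathbb R}\frac{f(x+s)-a}{s^2}ds=\int_{\mathbb T}\frac{f(x+s)-a}{4\sin^2(s/2)}ds\ge\frac\pi2(\bar f-a).$$
This gives the rate $\pi(1-|K|)/20\ge\mu$. For $K=1$ and $f\ge h$, use instead $1-\rho\ge4h^2/(\pi^2+4h^2)$ on $|s|\le\pi$. Maxima are treated in the same way. ∎

### 2.4. The basic identity

For $m\ge\|f'\|_\infty$ put
$$\sigma=u+m,\qquad X=s\sigma=f(x+s)-f(x)+ms .$$
Then $X_s=q+m\ge0$. Since $su_s=X_s-\sigma$, wherever $X\ne0$ we have
$$\boxed{\ \frac{G(u)}{s^2}=\Psi\,\frac{X_s}{X^2}+\partial_s\frac{A(u)}X,\qquad\Psi=\sigma G(u)+A(u).\ }\tag{7}$$
Explicitly,
$$\Psi=\frac{(p-u)P_m(p,u)}{(1+u^2)^2},\qquad P_m(p,u)=(p-u)(1+u^2)+2(u+m)(1+pu).$$

**Lemma 5.** If $0<m<L_*$, $-m\le u\le p\le m$ and $p>-m$, then $P_m(p,u)>0$.

*Proof.* $P_m$ is affine in $p$, and $P_m(u,u)=2(u+m)(1+u^2)$. It therefore suffices to consider $p=m$. The case $u\ge0$ is clear. For $0<z\le m$,
$$P_m(m,-z)=-2zm^2+3(1+z^2)m+z^3-z .\tag{8}$$
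This concave quadratic in $m$ is positive at $m=z$, and its larger root is $\ell(z)\ge L_*$. ∎

## 3. The slope maximum principle

By the symmetry $x\mapsto-x$, it suffices to study a point where $p=f'(x)=\|f'\|_\infty>0$. There $f''(x)=0$, so (5) and (6) give
$$-\partial_xN[f](x)=J_K:=\int\big(G(u)+KG(v)\big)\frac{ds}{s^2}.\tag{9}$$

**Proposition 6.** Let $f>0$.

(a) If $p\le\sqrt3$, then $J_K\ge(1-|K|)J_0\ge0$. If moreover the period is $2\pi$, then $J_0\ge p/11$.

(b) For $L<L_*$ there is $K_0(L)>0$ such that $J_K\ge0$ whenever $p\le L$ and $|K|\le K_0(L)$.

*Proof.* **Step 1: a change of variable.** Take $m=p$ in (7), and let $a=f(x)$. Since $X_s\ge0$ and $X_s(0)=2p$, we have $X\neq0$ and $0<\sigma\le2p$ for $s\ne0$. The term $A(u)/X$ tends to zero at $0$ and $\pm\infty$. Thus $J_0=\int\Psi X_sX^{-2}ds$.

The function $\zeta=s(1+iv)$ is smooth and never vanishes, and $\zeta_s=1+ip-iX_s$. From $\int\zeta_s\zeta^{-2}ds=0$ we obtain
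$$\int\frac{G(v)}{s^2}ds=\operatorname{Im}\int\frac{(1+ip)^2}{\zeta^2}ds=\operatorname{Re}\int\frac{(1+ip)X_s}{\zeta^2}ds=\int\sigma^2B'(v)\frac{X_s}{X^2}ds .$$

Set $\nu=1+2a/X$, so that $v=p-\nu\sigma$. The function $\nu$ maps $s<0$ monotonically onto $(-\infty,1)$, and $s>0$ monotonically onto $(1,\infty)$. It pushes the measure $|d\nu|=2aX_sX^{-2}ds$ forward to Lebesgue measure, and
$$2aJ_K=\int I_K\,|d\nu|,\qquad I_K=\Psi+K\sigma^2B'(v).\tag{10}$$
Positivity of $f$ gives
$$|u|\le v<p\quad\text{if }0<\nu<1,\qquad\qquad v\le-|u|\quad\text{if }\nu>1.\tag{11}$$
Let $\beta=1/(1+p^2)$ and $\Gamma(\nu)=4p^2B'(p-2p\nu)$. Then
$$\int_{-\infty}^0\Gamma=0,\qquad\int_0^1\Gamma=4p^2\beta,\qquad\int_1^\infty\Gamma=-4p^2\beta.\tag{12}$$

**Step 2: elementary inequalities.** Assume $p=\tan\theta$ with $0<\theta\le\pi/3$. Define
$$R(z)=\operatorname{Re}\frac{(1+ip)^2}{(1-ip)(1+iz)^2}=\beta\,\frac{(1-3p^2)(1-z^2)+2p(3-p^2)z}{(1+z^2)^2}.$$
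Then
$$\Psi=4p^2\beta-\sigma^2R(u),\qquad\beta-R(z)=\beta\,\frac{(p-z)^2\,[(z+p)^2+3-p^2]}{(1+z^2)^2}\ge0.\tag{13}$$
For the first identity, both sides agree at $u=-p$ and have $u$-derivative $-\sigma A''(u)$. The second follows by expansion. In particular, $\Psi\ge\beta(4p^2-\sigma^2)\ge0$.

For $z=\tan\psi$ with $|\psi|<\pi/2$,
$$B'=\frac{\cos^2\psi\cos(\theta-2\psi)}{\cos\theta},\quad R=\frac{\cos^2\psi\cos(3\theta-2\psi)}{\cos\theta},\quad A''=\frac{2\cos^3\psi\cos(2\theta-3\psi)}{\cos^2\theta}.\tag{14}$$
Since $3-p^2\ge0$ and $dR/d\psi=2\sec\theta\cos\psi\sin(3\theta-3\psi)$,
$$R(z)\le R(|z|),\qquad R\text{ is nondecreasing on }[0,p].\tag{15}$$

The function $\cos^3\psi\cos(2\theta-3\psi)$ vanishes at $\pm\pi/2$ and has derivative $3\cos^2\psi\sin(2\theta-4\psi)$. Its critical points are $\theta/2+n\pi/4$ for $n=-2,-1,0,1$, with respective values
$$\sin^4\tfrac\theta2,\qquad-\cos^4(\tfrac\pi4-\tfrac\theta2),\qquad\cos^4\tfrac\theta2,\qquad-\cos^4(\tfrac\pi4+\tfrac\theta2).$$
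Its value at $\psi=\theta$ is $\cos^4\theta$, corresponding to $A''(p)=2\beta$. Since $\sin(\theta/2)\le\cos\theta$, we conclude:

* **(A1)** The set $\{A''>2\beta\}$ is a bounded interval with right endpoint $p$.
* **(A2)** $A''\ge-2\beta$ on $[p,\infty)$, and on all of $\mathbb R$ if $\theta\le\pi/6$.

Finally, let $T_K(\tau)=\tau^2[\beta-KB'(p-\tau)]$. Then $T_K'(\tau)=\tau[2\beta-KA''(p-\tau)]$, and (13) gives
$$I_K-K\Gamma(\nu)\ge\nu^{-2}\big[T_K(2p\nu)-T_K(\sigma\nu)\big].\tag{16}$$

**Step 3: $J_1\ge0$.** If $\nu<0$, then (A1) and (16) give $I_1\ge\Gamma$.

On $[0,\infty)$, (A1) shows that $T_1$ first decreases from $0$ and then increases. Moreover $T_1(2p)>0$, because $B'(-p)=(1-3p^2)\beta^2<\beta$. For $\nu>1$, the maximum of $T_1$ on $[0,2p\nu]$ is therefore attained at $2p\nu$. Again $I_1\ge\Gamma$.

If $0<\nu<1$, then $0\le v<p$, so $B'(v)\ge(1+v^2)^{-1}\ge\beta\ge R(u)$. Hence $I_1\ge4p^2\beta$.

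By (12), these three lower bounds have total integral zero.

**Step 4: $J_{-1}\ge0$.** By (A2) and (16), $I_{-1}\ge-\Gamma$ for $\nu<0$, and for all $\nu\neq0$ if $\theta\le\pi/6$. By (12), it remains to show that $\nu>0$ contributes nonnegatively when $\pi/6<\theta\le\pi/3$. Put $y=\sqrt3p\in(1,3]$ and
$$D=\frac{3y-1}2-4p^2\beta=\frac{3(y-1)^3}{2(3+y^2)} .$$
This is increasing in $y$, so $0<D\le1$. We show that the ranges $0<\nu<1$ and $\nu>1$ contribute at least $-D$ and $D$, respectively, to (10).

*The range $0<\nu<1$.* Write $v=\tan(\theta-\chi)$ with $0<\chi\le\theta$. By (11) and (15), $R(u)\le R(v)$. Using (14) and $\nu\sigma=p-v$, we get
$$\sigma^2[R(u)+B'(v)]\le2\sec^2\theta\;\nu^{-2}\sin^2\chi\cos2\chi .$$
Since $u\le v$,
$$\frac1\nu\le\frac{p+v}{p-v}=\sin2\theta\cot\chi-\cos2\theta .$$
Thus $\chi\le\chi_\nu$, where $\chi_\nu\in(0,\theta)$ is the angle giving equality. Note that $\nu^{-2}d\nu=\sin2\theta\,\csc^2\chi_\nu\,d\chi_\nu$. The function $\sin^2\chi\cos2\chi$ increases on $[0,\pi/6]$ to its global maximum $1/8$. Therefore
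$$\int_{0<\nu<1}\sigma^2[R(u)+B'(v)]\,|d\nu|\le4p\Big[\int_0^{\pi/6}\cos2\chi\,d\chi+\frac18\int_{\pi/6}^\theta\csc^2\chi\,d\chi\Big]=\frac{3y-1}2 .$$
By (13), this range contributes at least $-D$.

*The range $\nu>1$.* It suffices to prove $I_{-1}\ge D\nu^{-2}$. This is the inequality
$$\Psi\ge\sigma^2W(v),\qquad W(z)=B'(z)+\frac D{(p-z)^2}.\tag{17}$$
We first show that $W_+=\max(W,0)$ is nondecreasing on $(-\infty,0]$. The function $V=(p-z)^2W$ satisfies $V'=(z-p)A''$ and $V(-\infty)=D-1\le0$. Write $z=-\tan\chi$, so that $A''$ has the sign of $\cos(2\theta+3\chi)$. As $z$ increases, it passes through at most three intervals.

* Where $2\theta+3\chi\ge3\pi/2$, we have $V'\le0$, hence $W\le0$.
* Where $\pi/2\le2\theta+3\chi\le3\pi/2$, we have $V'\ge0$, so $W_+=V_+/(p-z)^2$ is nondecreasing.
* Where $2\theta+3\chi\le\pi/2$, both $B'=\sec\theta\cos^2\chi\cos(\theta+2\chi)$ and $D/(p-z)^2$ increase with $z$.

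Since $\Psi\ge0$ and $v\le-|u|$, it is enough to check (17) with $v$ replaced by $-|u|$. Write $|u|=\tan\phi$ with $0\le\phi\le\theta$. By (13), (15) and $\sigma\le p+|u|$,
$$\Psi-\sigma^2W(-|u|)\ge4p^2\beta-D-Y_+,$$
where
$$Y=(p+|u|)^2[R(|u|)+B'(-|u|)]=2\sec^3\theta\,\cos2\theta\,\sin^2(\theta+\phi)\cos(\theta-2\phi).$$
If $\theta\ge\pi/4$, then $Y\le0$ and $4p^2\beta\ge2>D$, proving (17).

Suppose $\theta<\pi/4$. The derivative of $\sin^2(\theta+\phi)\cos(\theta-2\phi)$ is $2\sin(\theta+\phi)\cos3\phi$, so $Y$ is largest at $\phi=\pi/6$. This gives
$$Y_+\le\frac{(3-y^2)(y+1)^3}{4(3+y^2)}.$$
With $\xi=y-1>0$,
$$4(3+y^2)(4p^2\beta-D-Y_+)\ge16y^2-6(y-1)^3-(3-y^2)(y+1)^3=24\xi+36\xi^2+16\xi^3+8\xi^4+\xi^5>0.$$
This proves (17), and hence $J_{-1}\ge0$.

**Step 5: conclusion.** Since $J_K$ is affine in $K$, Steps 3 and 4 give $J_K\ge(1-|K|)J_0\ge0$.

For period $2\pi$ we have $|f(x+s)-a|\le\pi p$. Thus $|X|\ge3\pi p$ implies $|s|\ge2\pi$ and $|u|\le p/2$, and then $\Psi\ge7p^2/16$. It follows that $J_0\ge7p/(24\pi)\ge p/11$.

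For (b), we may assume $\sqrt3\le p\le L$. Lemma 5 and compactness give $\Psi\ge c(L)(2p-\sigma)$. Also
$$|\Gamma(\nu)-\sigma^2B'(v)|=\Big|\int_\sigma^{2p}rA''(p-\nu r)\,dr\Big|\le C(L)(2p-\sigma).$$
So $I_K\ge K\Gamma$ when $|K|\le c(L)/C(L)$, and (12) finishes the proof. ∎

## 4. Hölder continuity of the slope

In this section $\|f'\|_\infty\le L<L_*$, and constants depend only on $L$. Put
$$U_r(x)=\mathrm{PV}\!\int_{|s|>r}\frac{ds}{s(1+u^2)} .$$

**Lemma 7.** There are $\eta_0,c,C>0$ with the following property. Let $b=f''(x)$, $r>0$ and $\eta=|b|r\le\eta_0$. Suppose
$$q-p\le bs\quad(|s|\le r),\qquad q-p\le2\eta\sqrt{|s|/r}\quad(s\in\mathbb R).$$
Then
$$\partial_xN_0[f](x)+bU_r(x)\le\frac{C\eta}r-c\int_{|s|>r}\frac{|p-u|}{s^2}ds .$$

*Proof.* Fix $m\in(L,L_*)$ and define
$$j(p,u)=\frac{P_m(p,u)}{(u+m)^2(1+u^2)^2}.$$
This is smooth on $[-L,L]^2$. By Lemma 5 and compactness, $(q+m)j\ge c$ whenever $u\le p+\eta_0$, if $\eta_0$ is small. Equations (5) and (7) give
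$$\partial_xN_0=\mathrm{PV}\!\int\Big[(q+m)j\,\frac{u-p}{s^2}-\frac b{s(1+u^2)}\Big]ds .$$

For $|s|\le r$, averaging the first hypothesis gives $E:=p+bs/2-u\ge0$. In particular $u\le p+\eta_0$. Since $q+m=su_s+u+m$, the integrand equals
$$-(q+m)j\frac E{s^2}+\frac b2\,j\,u_s+\frac bs\Big[\frac{(u+m)j}2-\frac1{1+u^2}\Big].$$
The first term is at most $-cE/s^2$. The second is an exact $s$-derivative, whose integral over $[-r,r]$ is $O(|b|)$. The bracket vanishes at $u=p$, so the third term is at most
$$C|b|\,\frac{E+|bs|}{|s|}\le C\eta\frac E{s^2}+Cb^2 .$$
For small $\eta_0$, the integral over $|s|\le r$ is therefore at most $C\eta/r$.

For $|s|>r$, use
$$(q+m)j\,(u-p)\le-c|u-p|+C(u-p)_+,\qquad (u-p)_+\le2\eta\sqrt{|s|/r}.$$
Integration against $s^{-2}ds$ completes the proof. ∎

**Proposition 8.** There are $\alpha\in(0,\frac12]$ and $C$ with the following property. Let $f\ge h>0$ solve (1) with $|f_x|\le L$. For $\delta\ge0$, set
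$$H_\delta(t)=\sup_{x\ne y}\frac{(f_x(x,t)-f_x(y,t)-\delta)_+}{|x-y|^\alpha}.$$
Then $H_\delta(t)\le\max\{Ch^{-\alpha},\min(H_\delta(0),Ct^{-\alpha})\}$.

*Proof.* Write $H=H_\delta(t)$. It suffices to show that $H'\le-cH^{1+1/\alpha}$ at almost every time at which $H\ge C_1h^{-\alpha}$, for a large constant $C_1\ge1$.

At such a time the supremum is attained at some $x\ne y$. Put $r=|x-y|$ and $\omega(\xi)=\delta+H\xi^\alpha$. Since $Hr^\alpha\le2L$, the ratio $r/h\le(2L/C_1)^{1/\alpha}$ is as small as we wish.

Maximality gives $f''(x)=f''(y)=b:=\omega'(r)\operatorname{sgn}(x-y)$. Thus $\eta=|b|r=\alpha Hr^\alpha\le\alpha\omega(r)\le2L\alpha$. It also gives
$$f'(x+s)-f'(x)\le\omega(|x-y+s|)-\omega(r).$$
Concavity of $\omega$ and the inequality $(1+\tau)^\alpha-1\le2\alpha\sqrt\tau$ show that Lemma 7 applies to $f$ at $x$, provided $\alpha$ is small. In the same way it applies to $-f$ at $y$.

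We have
$$u(x,s)-u(y,s)=\frac1s\int_y^x\big(f'(z+s)-f'(z)\big)dz.$$
Hence, for $|s|\ge r$,
$$|u(x,s)-u(y,s)|\le\min\Big\{\frac{2Lr}{|s|},\ \omega(r)\sqrt{r/|s|}\Big\}.$$
The first bound gives $|U_r(x)-U_r(y)|\le4L$. The second gives
$$|f'(x)-u(x,s)|+|f'(y)-u(y,s)|\ge\omega(r)/2\qquad(|s|\ge4r).$$
Under $f\mapsto-f$, $N_0$ changes sign and $U_r$ is unchanged. Adding the two applications of Lemma 7 therefore yields
$$\partial_xN_0(x)-\partial_xN_0(y)\le(C\alpha-c/4)\,\omega(r)/r .$$
By (4) and (6),
$$|\partial_xN_1(x)-\partial_xN_1(y)|\le C\Big(\frac{|b|r}h+\frac{\omega(r)}h+\frac r{h^2}\Big)\le\frac{C\omega(r)}h,$$
where we used $r/h\le(r/h)^\alpha\le Hr^\alpha$.

Choose $\alpha$ small and then $C_1$ large. We obtain $r^\alpha H'\le-c\,\omega(r)/r$. Hence $H'\le-cH/r\le-c'H^{1+1/\alpha}$. ∎

## 5. Higher derivatives

Write $M_k=\|\partial_x^kf\|_\infty$. The next lemma holds for any finite $L$.

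**Lemma 9.** Suppose $f\ge h>0$, $|f'|\le L$ and $[f']_{C^\alpha}\le H$, with $0<\alpha\le\frac12$. If $k\ge2$ and $\pm f^{(k)}(x)=M_k$, then
$$\pm\partial_x^kN[f](x)\le C-cM_k^{1+1/k},$$
where $c,C>0$ depend only on $k,\alpha,L,H,h$.

*Proof.* We treat the plus sign; the other is identical. Put $g=f^{(k)}$ and $\delta_sg=g(x+s)-g(x)\le0$. Then $g'(x)=0$, and $\mathcal D=\int|\delta_sg|s^{-2}ds$ is finite.

Define $\lambda\ge1$ by $\lambda^{k-1-\alpha}=\max(1,M_k)$. Interpolation gives $M_j\le C\lambda^{j-1-\alpha}$ for $2\le j\le k$. Consequently
$$\begin{aligned}|\partial_x^iu|&\le C\lambda^{i-\alpha}\min(1,|\lambda s|^{-1/2})&&(1\le i\le k-1),\\ |\partial_x^j(u-p)|&\le C\lambda^{j-\alpha}\min(1,|\lambda s|)&&(1\le j\le k-2),\\ |u-p|&\le C\min(1,|\lambda s|).\end{aligned}\tag{18}$$

Let $\varphi(u)=(1+u^2)^{-1}$ and differentiate $N_0=\mathrm{PV}\int(u-p)\varphi(u)\,ds/s$ a total of $k$ times. Three terms in $\partial_x^k[(u-p)\varphi(u)]$ need separate treatment:
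$$\varphi(u)\frac{\delta_sg}s,\qquad(u-p)\varphi'(u)\frac{\delta_sg}s,\qquad k\varphi'(u)u_x\int_0^1\delta_{\tau s}g\,d\tau .$$
The first contributes at most $-\mathcal D/(1+L^2)$. Since $|u-p|+|su_x|\le2H|s|^\alpha$, the other two contribute at most
$$C\int|s|^{\alpha-2}|\delta_sg|\,ds\le C\varepsilon^\alpha\mathcal D+C_\varepsilon M_k .$$
Fix $\varepsilon$ small enough to absorb the multiple of $\mathcal D$.

Every remaining term is a multiple of $\varphi^{(n)}(u)\,\partial_x^j(u-p)\prod_{l=1}^n\partial_x^{i_l}u$. Here $j\le k-2$, $1\le i_l\le k-1$, $j+\sum i_l=k$, and $n\ge2$ if $j=0$. By (18), such a term is bounded by $C\lambda^{k-2\alpha}\min(|\lambda s|,|\lambda s|^{-1/2})$. It therefore contributes $O(\lambda^{k-2\alpha})$.

Since $Z^{(k+1)}(x)=0$, $\partial_x^kN_1$ is the imaginary part of a sum of terms $\Phi^{(n-1)}(Z)\prod_{l=1}^nZ^{(i_l)}$, with $n\ge2$, $i_l\ge1$ and $\sum i_l=k+1$. By (4), these are $O(\lambda^{k-1})$. Altogether,
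$$\partial_x^kN(x)\le-c\mathcal D+C\lambda^{k-2\alpha}.$$

This suffices if $M_k\le1$. Otherwise take $r=\Lambda/\lambda$ with $\Lambda\ge1$. Then
$$\int_0^r|\delta_sg|\,ds=rM_k-\big(f^{(k-1)}(x+r)-f^{(k-1)}(x)\big)\ge(\Lambda-C\Lambda^\alpha)\lambda^{k-2-\alpha}.$$
For large fixed $\Lambda$ this gives $\mathcal D\ge c\lambda^{k-\alpha}$. Young's inequality and $\lambda^{k-\alpha}\ge M_k^{1+1/k}$ finish the proof. ∎

## 6. Proof of Theorem 1

We may assume $L>0$.

### Smooth periodic data

Let $f_0\ge h$ be smooth and periodic, at first with arbitrary slope. Consider $f_t=\varepsilon f_{xx}+N[f]$ with $0<\varepsilon\le1$. By Lemma 3, $N$ loses fewer than two derivatives. The usual contraction and bootstrap for semilinear heat equations thus give a smooth solution, which continues while its $C^2$ norm is bounded and its minimum stays away from zero.

As long as $\|f-f_0\|_{C^2}\le h/2$, Lemma 9 gives $M_k'\le C_k$ for all $k\ge2$, because the viscous term has a favourable sign at extrema. Then $f_t$ is bounded in $C^2$, uniformly in $\varepsilon$. These bounds therefore persist for a time depending only on $h$ and $\|f_0\|_{C^4}$. Letting $\varepsilon\to0$ gives a local smooth solution of (1).

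Now suppose $\|f_0'\|_\infty<L$, where $K,L$ satisfy (H). By Proposition 6 and continuity, $\|f_x(t)\|_\infty$ is nonincreasing. Lemma 4 gives $h\le f\le\max f_0$. Proposition 8 with $\delta=0$, followed by Lemma 9, bounds every $M_k$ uniformly in time. Hence the solution is global.

To prove the derivative estimate in (2) at time $t_0$, use the invariance $f\mapsto\tau^{-1}f(\tau x,\tau t)$ to arrange $\min(t_0,h)=1$. Proposition 8 gives $[f_x]_{C^\alpha}\le C(L)$ on $[t_0-\frac12,t_0]$. On this interval $M_k'\le C-cM_k^{1+1/k}$, with constants depending only on $k,L$. Thus $M_k(t_0)\le C(k,L)$.

### Existence: (i) and (iv)

Let $\varrho_n$ be standard mollifiers. For periodic data put
$$f_0^n=\bar f+(1-n^{-1})(\varrho_n*f_0-\bar f).$$
For general data, take a smooth cutoff $0\le\chi\le1$ equal to 1 on $[-1,1]$ and supported in $[-2,2]$. Let $g_n$ be the $8n$-periodic extension of $\chi(x/n)(f_0-h)$ from $[-4n,4n]$, and put
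$$f_0^n=h+(1-n^{-1/2})\,\varrho_n*g_n .$$
In both cases, for large $n$, the data are positive, have slope less than $L$, and take values in $[\inf f_0,\sup f_0]$. They converge locally uniformly to $f_0$.

In case (i), the corresponding solutions $f^n$ satisfy (2). In case (iv), Lemma 4 gives $f^n\ge(1-e^{-\mu t})\bar f$. Applying (2) from time $t/2$ then gives $M_k(t)\le C_k\min(t,1)^{1-k}$.

In either case, for $t,|s|\le1$,
$$\frac{|B(u)|+|B(v)|}{|s|}\le\frac C{|s|+t}.$$
By (3) and the tail bound in Lemma 3, $|f^n_t|\le C(1+|\log t|)$ for $t\le1$. A subsequence therefore converges, locally smoothly for $t>0$, to a global solution that attains $f_0$ uniformly. The stated bounds pass to the limit.

### Uniqueness: (ii)

Suppose $\mathfrak c(f_0)<\delta<1/10$. Then $H_\delta(0)$ is bounded along the approximating sequence. Proposition 8 gives $r_1>0$, independent of $t$, such that
$$|f_x(x+s,t)-f_x(x,t)|\le1/10\qquad(|s|\le r_1).\tag{19}$$

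Let $\tilde f$ be another solution with the same datum and slope at most $L$. Put $w=\tilde f-f$ and $S(t)=\|w(t)\|_\infty$. Both solutions are bounded away from zero on $[0,T]$.

Fix $t>0$. Since $w_{tt}$ is bounded near $t$, the upper right derivative $D^+S(t)$ is at most $\limsup\pm w_t(x_n,t)$, for some sign and some sequence with $\pm w(x_n,t)\to S(t)$. Translating by $x_n$ and passing to a limit, we may assume that $\pm w(x,t)=S(t)$ at a point $x$. There the two solutions have the same slope $p$, and $\pm(\tilde u-u)s\le0$.

We claim that
$$(B(\tilde u)-B(u))(\tilde u-u)\ge0\qquad(|s|\le r_1).$$
If $L<1/\sqrt3$, this holds with any $r_1$, because $B'>0$ on $[-L,L]$. Under (19) we have $|u-p|\le1/10$, and $B$ is nondecreasing on $[p-1,p+1]$. If $|\tilde u-p|>1$, then $|B(\tilde u)|\ge1/10\ge|B(u)|$, and $B(\tilde u)$ has the sign of $\tilde u-u$. This proves the claim.

Consequently the range $|s|\le r_1$ contributes nonpositively to $\pm(N_0[\tilde f]-N_0[f])(x)$. The remaining range contributes at most $CS/r_1$. By (3) and the positive lower bounds, $|N_1[\tilde f]-N_1[f]|(x)\le CS$. Thus $D^+S\le CS$ on $(0,T)$. Since $S(0+)=0$, we get $S\equiv0$.

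### Periodic solutions: (iii)

The estimates with rate $\mu$ follow from Lemma 4 and Proposition 6(a), applied to $f^n$.

In all cases Lemma 4 shows that $g=f-\bar f$ decays exponentially in $L^\infty$. The linearization of (1) at $\bar f$ has Fourier symbol $-\pi|n|(1-Ke^{-2\bar f|n|})$. Its modulus is nondecreasing in $|n|$, since $|(1-z)e^{-z}|\le1$ for $z\ge0$. The spectral gap on mean-zero functions is therefore $\lambda_1$.

By Lemma 3, (2) and interpolation, the nonlinear remainder has $H^k$ norm at most $C\|g\|_{C^{k+2}}^2\le C\|g\|_{L^2}^{3/2}$ for $t\ge1$. Hence
$$\frac d{dt}\|g\|_{H^k}\le\big(-\lambda_1+C\|g\|_{L^2}^{1/2}\big)\|g\|_{H^k}.$$
Since $\|g\|_{L^2}^{1/2}$ is integrable in time, Gronwall's inequality and Sobolev embedding give the rate $\lambda_1$.

Finally, differentiate (3), multiply by $p$, integrate by parts in $x$, and symmetrize under $(x,s)\mapsto(x+s,-s)$. This gives
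$$\int_{\mathbb T}p\,\partial_xN_0\,dx=-\frac12\int_{\mathbb T}\int_{\mathbb R}\frac{(q-p)^2}{s^2}\,\frac{1-u^2+(p+q)u}{(1+u^2)^2}\,ds\,dx .$$
The factor $1-u^2+(p+q)u$ is at least $1-3L^2$. It is also at least $1-\frac12(p-u)^2-\frac12(q-u)^2$. Under either hypothesis of (ii), it thus has a positive lower bound for $|s|\le r_1$. The range $|s|>r_1$ contributes $O(1)$.

By (4), (6) and one integration by parts, $\int_{\mathbb T}p\,\partial_xN_1\,dx=O(1/h)$. Therefore
$$\frac d{dt}\|f_x\|_{L^2}^2+c\|f_x\|_{\dot H^{1/2}}^2\le C,$$
which gives $f\in L^2(0,T;H^{3/2})$. ∎

## 7. Proof of Theorem 2

By (9) and the local existence result in §6, it suffices to find a smooth positive periodic function with $f'(0)=\|f'\|_\infty=p=L$ and $J_K<0$ at $x=0$. Scaling then makes the period $2\pi$.

We may start from an $L$-Lipschitz profile $F$ that is affine with slope $p$ near $0$. Restrict it to $[-n,n]$, extend it periodically by even reflection, mollify with an even kernel, and add $1/n$. By dominated convergence, $J_0$ converges to its value for $F$. The same holds for $J_1$ if $F\ge0$ and $F(0)>0$.

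**(a)** First take $F(s)=|1+ps|$ and use the variable $\tau=-2/s$. Then $(u,v)=(p,\tau-p)$ for $s>-1/p$, and $(u,v)=(\tau-p,p)$ for $s<-1/p$. Since $G(p)=0$,
$$J_1=\tfrac12\int_{\mathbb R}G=\tfrac12\big(A(-\infty)-A(\infty)\big)=0 .$$
For small $\varepsilon>0$, replace $F$ on $s\le-2/\varepsilon$ by $1+(\varepsilon-p)s$. The new profile is nonnegative and $p$-Lipschitz, and
$$J_1=\frac12\int_0^\varepsilon\big[G(\varepsilon-p)-G(\tau-p)+G(p-\varepsilon+\tau)\big]d\tau=\frac{\varepsilon^2}4\big[A''(p)-A''(-p)\big]+O(\varepsilon^3).$$
With $p=\tan\theta$, formula (14) gives
$$A''(p)-A''(-p)=4\cos\theta\sin2\theta\sin3\theta .$$
This is negative for $\pi/3<\theta<\pi/2$. Thus $J_1<0$ for a smooth periodic approximation. For that function, $J_K<0$ for all $K$ near 1.

**(b)** Let $z$ minimize $\ell$, so that $z<\ell(z)=L_*<p$. Put $s_0=2p/(p-z)$ and
$$F(s)=\begin{cases}ps,&s\le1,\\ p(2-s),&1\le s\le s_0,\\-zs,&s\ge s_0.\end{cases}$$
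Then, by (8),
$$J_0=\frac{A(-z)+(p-z)G(-z)}{2p}=\frac{(p+z)P_p(p,-z)}{2p(1+z^2)^2}<0 .$$
Take a smooth periodic approximation and add a large constant. This leaves $J_0$ unchanged, while $|J_K-J_0|\le C/\min f$ by (4) and (6). Hence $J_K<0$ for all $|K|\le1$. ∎

## References

1. D. Alonso-Orán, R. Granero-Belinchón, *Global existence and decay of the inhomogeneous Muskat problem with Lipschitz initial data*, arXiv:2108.11111.
2. L. C. Berselli, D. Córdoba, R. Granero-Belinchón, *Local solvability and turning for the inhomogeneous Muskat problem*, Interfaces Free Bound. 16 (2014).
3. S. Cameron, *Global well-posedness for the two-dimensional Muskat problem with slope less than 1*, Anal. PDE 12 (2019).
4. S. Cameron, *Global wellposedness for the 3D Muskat problem with medium size slope*, arXiv:2002.00508.
5. Á. Castro, D. Córdoba, C. Fefferman, F. Gancedo, M. López-Fernández, *Rayleigh–Taylor breakdown for the Muskat problem with applications to water waves*, Ann. of Math. 175 (2012).
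6. P. Constantin, D. Córdoba, F. Gancedo, R. M. Strain, *On the global existence for the Muskat problem*, J. Eur. Math. Soc. 15 (2013).
7. P. Constantin, F. Gancedo, R. Shvydkoy, V. Vicol, *Global regularity for 2D Muskat equations with finite slope*, Ann. Inst. H. Poincaré Anal. Non Linéaire 34 (2017).
8. P. Constantin, A. Tarfulea, V. Vicol, *Long time dynamics of forced critical SQG*, Comm. Math. Phys. 335 (2015).
9. P. Constantin, V. Vicol, *Nonlinear maximum principles for dissipative linear nonlocal operators and applications*, Geom. Funct. Anal. 22 (2012).
10. D. Córdoba, F. Gancedo, *A maximum principle for the Muskat problem for fluids with different densities*, Comm. Math. Phys. 286 (2009).
11. D. Córdoba, O. Lazar, *Global well-posedness for the 2D stable Muskat problem in $H^{3/2}$*, arXiv:1803.07528.
12. R. Granero-Belinchón, S. Shkoller, *Well-posedness and decay to equilibrium for the Muskat problem with discontinuous permeability*, Trans. Amer. Math. Soc. 372 (2019).
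13. A. Kiselev, F. Nazarov, A. Volberg, *Global well-posedness for the critical 2D dissipative quasi-geostrophic equation*, Invent. Math. 167 (2007).
14. N. Patel, N. Shankar, *Global results for the inhomogeneous Muskat problem*, arXiv:2102.07754.
15. Y. Xu, S. Cameron, K. Chen, R. Hu, Q.-H. Nguyen, *The Muskat problem with a large slope*, arXiv:2411.01501.
16. A. Zlatoš, *The 2D Muskat problem II: Stable regime small data singularity on the half-plane*, arXiv:2401.14660.
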